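\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\zero}{\boldsymbol{0}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Symmetric Venn diagrams]{An Erd\H{o}s--Szemer\'{e}di theorem for symmetric Venn diagrams}
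\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an integer $k\geq 2$ and a set $W\subset\{0,\ldots,k\}$ containing $0$ and $k$. We prove that, for some $c=c(k)>0$ and all large $n$, every family of more than $(2-c)^n$ subsets of $[n]$ has members $A_1,\ldots,A_k$ such that, for every $I\subset[k]$,
\begin{equation*}
\bigcap_{j\in I}A_j\setminus\bigcup_{j\notin I}A_j\neq\emptyset\quad\Longleftrightarrow\quad |I|\in W.
\end{equation*}
The case $W=\{0,1,k\}$ is the Erd\H{o}s--Szemer\'{e}di sunflower conjecture, recently proved by Buci\'{c}, He, and Lee. We also replace the triply exponential bound in the same-set hitting theorem of H\k{a}z\l{}a, Holenstein, and Mossel by a polynomial one for all distributions on bits with permutation-invariant support.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{$k$-sunflower} consists of $k$ distinct sets such that every point lies in none, exactly one, or all of them. This notion goes back to Erd\H{o}s and Rado \cite{ER60}. In 1978, Erd\H{o}s and Szemer\'{e}di \cite{ES78} showed that a family $\cA$ of subsets of $[n]=\{1,\ldots,n\}$ with no $k$-sunflower satisfies
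\begin{equation*}
|\cA|\leq 2^{n-c_k\sqrt{n}}
\end{equation*}
for large $n$, and they conjectured that
\begin{equation}\label{eq:ES}
|\cA|\leq (2-c_k)^n .
\end{equation}
For $k=3$, Alon, Shpilka, and Umans \cite{ASU13} reduced the conjecture to the cap set problem, which was then solved by Ellenberg and Gijswijt \cite{EG17} using the method of Croot, Lev, and Pach \cite{CLP17}. Naslund and Sawin \cite{NS17} applied Tao's slice rank formulation of that method directly and obtained
\begin{equation*}
|\cA|\leq \left(3/2^{2/3}\right)^{n+o(n)}.
\end{equation*}
The limitations of slice rank are studied by Karingula and Lovett \cite{KL26}. For general $k$, the work of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ21} and its refinements gave
\begin{equation*}
|\cA|\leq 2^{n-c_kn/\log n},
\end{equation*}
and in 2026 Buci\'{c}, He, and Lee \cite{BHL26} proved \eqref{eq:ES} for every $k$. Later developments on sunflowers are described in \cite{SF26}.

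The sunflower condition prescribes which cells of a Venn diagram are empty. Given $A_1,\ldots,A_k\subset[n]$ and $I\subset[k]$, the \emph{cell} indexed by $I$ is the set of points of $[n]$ that belong to $A_j$ precisely when $j\in I$. A prescription that treats the $k$ sets symmetrically is given by a set $W\subset\{0,\ldots,k\}$. We call $(A_1,\ldots,A_k)$ a \emph{$W$-diagram} if its nonempty cells are exactly those with $|I|\in W$. The sets of a $W$-diagram are distinct as soon as $W$ has an element other than $0$ and $k$.

It is the empty cells that make such configurations hard to find. When no cell is required to be empty, the Sauer--Shelah lemma gives a bound polynomial in $n$, and the forbidden intersection theory of Frankl and R\"{o}dl \cite{FR87} addresses the sizes of the cells; see also Keevash and Long \cite{KeL20}. Now consider $k=5$ and $W=\{0,2,5\}$. Here we need five sets that cover each point of their union, outside their common intersection, exactly twice. No sunflower contains such sets, however many petals it has, and we know of no earlier exponential bound for this configuration.

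Our first result shows that \eqref{eq:ES} holds for every symmetric diagram that is not excluded for a trivial reason.

\begin{theorem}\label{thm:main}
Let $k\geq2$ and $\{0,k\}\subset W\subset\{0,\ldots,k\}$. There is a constant $c=c(k)>0$ such that, for all large $n$, every family $\cA$ of subsets of $[n]$ containing no $W$-diagram satisfies
\begin{equation*}
|\cA|\leq(2-c)^n.
\end{equation*}
\end{theorem}

\begin{remark}
Together with some elementary observations, the theorem determines the type of growth for every symmetric diagram with $W\not\subset\{0,k\}$.
\begin{enumerate}[(i)]
\item If $k\notin W$, the $2^{n-1}$ sets containing a fixed point include no $W$-diagram. If $0\notin W$, the same holds for the sets missing a fixed point.
\item If $W=\{0,\ldots,k\}$, a family with no $W$-diagram shatters no set of $2^k$ points, so its size is polynomial in $n$.
\item In all other cases, the largest family has size between $(1+c)^n$ and $(2-c)^n$ for large $n$. For the lower bound, note that there are at most $D^n$ diagrams, where $D=\sum_{s\in W}\binom{k}{s}<2^k$. Random selection followed by deletion leaves $\gtrsim(2^k/D)^{n/(k-1)}$ sets.
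\end{enumerate}
\end{remark}

The counting form of this problem was studied by H\k{a}z\l{}a, Holenstein, and Mossel \cite{HHM18} under the name \emph{same-set hitting}. We describe their setting for a binary alphabet. Let $\mu$ be a probability distribution on $\{0,1\}^k$ whose $k$ marginals are equal. Let $X^1,\ldots,X^k\in\{0,1\}^n$ be the rows of a random $k\times n$ matrix whose columns are independent with distribution $\mu$. Suppose that $\mu$ charges both constant columns and has \emph{correlation less than one}, which for bits means that no entry of a column is determined by the other entries. They proved that if $\PP(X^1\in\cA)=\delta\leq0.99$, then
\begin{equation}\label{eq:HHM}
\PP\left(X^1,\ldots,X^k\in\cA\right)\geq 1/\exp\exp\exp\left(\delta^{-C}\right).
\end{equation}
They also raised the problem of polynomial lower bounds and obtained one for symmetric distributions with $k=2$. For distributions of full support, a polynomial bound follows from reverse hypercontractivity; see Mossel, Oleszkiewicz, and Sen \cite{MOS13}. For $k=3$, a lower bound independent of $n$ was recently obtained without the correlation hypothesis \cite{SS26}.

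Our second result is a polynomial bound for any $k$, for distributions that may vanish on most columns.

\begin{theorem}\label{thm:hitting}
Let $k\geq2$ and $0\leq s<k$. Let $\mu$ be a distribution on $\{0,1\}^k$ with equal marginals that charges every column with $0$, $s$, $s+1$, or $k$ ones. There is a constant $C=C(\mu)$ such that, for all $n$ and all $f_1,\ldots,f_k:\{0,1\}^n\to[0,1]$,
\begin{equation*}
\E\prod_{j=1}^kf_j\left(X^j\right)\geq\Bigg(\E\prod_{j=1}^kf_j\left(X^1\right)\Bigg)^{C}.
\end{equation*}
\end{theorem}

A distribution on $\{0,1\}^k$ with correlation less than one charges two columns that differ in a single entry. If its support is invariant under permutations of the $k$ entries, it therefore charges two consecutive layers of the cube. This gives the following.

\begin{corollary}\label{cor:hitting}
Let $\mu$ satisfy the hypotheses of \eqref{eq:HHM} and have permutation-invariant support. Then, for some $C=C(\mu)$ and every $\cA\subset\{0,1\}^n$,
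\begin{equation*}
\PP\left(X^1,\ldots,X^k\in\cA\right)\geq\PP\left(X^1\in\cA\right)^C.
\end{equation*}
\end{corollary}

Corollary \ref{cor:hitting} is optimal apart from the value of $C$. We do not obtain a polynomial bound for all the distributions covered by \cite{HHM18}, and we make no attempt to optimize constants. For $W=\{0,1,k\}$ and its mirror image $W=\{0,k-1,k\}$, the exponential saving in Theorem \ref{thm:main} is due to \cite{BHL26}. Our proof does not use that result.

The central step is to find $k$ members of a large family, possibly with repetitions but not all equal, that cover every point $0$, $s$, or $k$ times. As in \cite{CLP17,EG17,NS17}, and as in Haemers' rank bound \cite{H79} for pairs, a family without such a configuration makes a certain tensor power diagonal. We estimate the norm of this tensor in place of its rank. Near a diagonal tensor, a change of bases brings the norm to exactly one, and the product of the determinants of the changes of basis is a holomorphic function of the entries. We gain an exponential factor whenever this function is nonconstant. To make it nonconstant, we identify some of the $k$ sets with one another, with multiplicities read off from the Euclidean algorithm for $s$ and $k-s$.

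The remaining steps turn this existence statement into a count. A sampling argument in the manner of Varnavides \cite{V59} and Fox and Lov\'{a}sz \cite{FL17} produces many configurations, and an exchange argument separates the repeated sets. The distribution obtained in this way depends on the family, which is harmless for Theorem \ref{thm:main}. For Theorem \ref{thm:hitting} we pass to a fixed distribution through a differential inequality. It combines the level-one inequality (see Chang \cite{C02}) with the conditioning that Razborov \cite{R92} and Raz \cite{R98} used to make correlated inputs independent. A related comparison of product measures, on the exponential scale, appears in \cite[Section 7]{KeL20}.

\textit{Outline.} Section \ref{sec:notation} fixes notation. Section \ref{sec:proof} states the existence result (Theorem \ref{thm:seed}) and deduces Theorems \ref{thm:main} and \ref{thm:hitting} from it. Appendix \ref{app:A} proves the existence result, and Appendix \ref{app:B} records some questions that remain open.

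\section{Notation}\label{sec:notation}

We identify subsets of $[n]$ with elements of $\{0,1\}^n$. A $k$-tuple of such elements is regarded as a matrix with $k$ rows. Its columns lie in $\{0,1\}^k$ and are written in bold. The number of ones in a column $\ba$ is its \emph{weight} $|\ba|$, and $L_s$ is the set of columns of weight $s$. The constant columns are $\zero$ and $\one$.

A \emph{law} is a probability distribution on $\{0,1\}^k$. It \emph{has marginals $p$} if each entry equals $1$ with probability $p$. The law $\Delta_p$ gives mass $p$ to $\one$ and mass $1-p$ to $\zero$. The symbol $\bff$ always stands for a tuple of functions $f_1,\ldots,f_k:\{0,1\}^n\to[0,1]$, where $n\geq0$ is arbitrary. For a law $\nu$ we define the counting operator
\begin{equation*}
\Lambda_\nu(\bff):=\E\prod_{j=1}^kf_j\left(X^j\right),
\end{equation*}
where the columns of $(X^1,\ldots,X^k)$ are independent with law $\nu$.

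The letters $c$ and $C$ denote positive constants that may change between occurrences. They never depend on $n$ or $\bff$. Logarithms are natural, and $\|\cdot\|$ is the Euclidean norm with respect to counting measure.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:hitting}}\label{sec:proof}

Both theorems rest on the following result, which is proved in Appendix \ref{app:A}.

\begin{theorem}\label{thm:seed}
Let $0<s<k$. There is a constant $c_0=c_0(k)>0$ such that, for all large $m$, every $B\subset\{0,1\}^m$ with $|B|\geq e^{-c_0m}2^m$ contains elements $u^1,\ldots,u^k$, not all equal, such that every column of $(u^1,\ldots,u^k)$ has weight $0$, $s$, or $k$.
\end{theorem}

We first convert this into a lower bound for $\Lambda_\nu(\bff)$, where $\nu$ has the desired support but depends on $\bff$ (Proposition \ref{prop:alllayers}). We then show how to change the law (Proposition \ref{prop:compare}). We begin with three simple lemmas.

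\begin{lemma}\label{lem:mix}
Let $K\geq1$, and let $\rho,\rho'$ be laws with $\Lambda_{\rho'}(\bff)\geq\Lambda_\rho(\bff)^K$ for all $\bff$. Then, for every law $\sigma$, every $t\in[0,1]$, and all $\bff$,
\begin{equation*}
\Lambda_{(1-t)\sigma+t\rho'}(\bff)\geq\Lambda_{(1-t)\sigma+t\rho}(\bff)^K.
\end{equation*}
\end{lemma}

\begin{proof}
Condition on which columns are drawn from $\sigma$, and on their values. Apply the hypothesis to the resulting functions of the other columns, and then average using Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:exchange}
Let $\ba,\bb$ be columns, and obtain $\ba',\bb'$ from them by exchanging their entries on a set $I\subset[k]$. Let $\rho$ be the law of a uniformly chosen term of the list $\ba,\bb$, and let $\rho'$ be that of a uniformly chosen term of the list $\ba,\bb,\ba',\bb'$. Then $\rho$ and $\rho'$ have the same marginals, and $\Lambda_{\rho'}(\bff)\geq\Lambda_\rho(\bff)^2$ for all $\bff$.
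\end{lemma}

\begin{proof}
A sample of $\rho'$ takes its entries on $I$ from one sample of $\rho$, and its other entries from an independent sample. In particular, the marginals agree. Draw the columns from $\rho$, and put $G=\prod_{j\in I}f_j(X^j)$ and $H=\prod_{j\notin I}f_j(X^j)$. Since $0\leq G,H\leq1$,
\begin{equation*}
\Lambda_{\rho'}(\bff)=(\E G)(\E H)\geq(\E GH)^2=\Lambda_\rho(\bff)^2.\qedhere
\end{equation*}
\end{proof}

In the next lemma we view columns as subsets of $[k]$, and write $\ba-i+j$ for $(\ba\setminus\{i\})\cup\{j\}$.

\begin{lemma}\label{lem:closure}
Let $0<s<k$ and $\cS\subset L_s$. Suppose that
\begin{enumerate}[(i)]
\item every element of $[k]$ lies in some member of $\cS$ and is missed by another;
\item if $\ba,\bb\in\cS$, $i\in\ba\setminus\bb$, and $j\in\bb\setminus\ba$, then $\ba-i+j\in\cS$.
\end{enumerate}
Then $\cS=L_s$.
\end{lemma}

\begin{proof}
Let $i\neq j$. We claim that some $\bb\in\cS$ contains $j$ and misses $i$. Choose $\bb',\bb''\in\cS$ with $i\notin\bb'$ and $j\in\bb''$. If $j\in\bb'$, take $\bb=\bb'$. Otherwise there is some $l\in\bb'\setminus\bb''$, and we take $\bb=\bb'-l+j$.

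By the claim and (ii), we have $\ba-i+j\in\cS$ whenever $\ba\in\cS$, $i\in\ba$, and $j\notin\ba$. Such moves connect any two members of $L_s$.
\end{proof}

We can now trade a portion of the constant columns for a whole layer.

\begin{proposition}\label{prop:onelayer}
Let $0<s<k$, let $\sigma$ be a law, and let $\gamma\in(0,1]$. Suppose that
\begin{equation*}
\delta:=\Lambda_{(1-\gamma)\sigma+\gamma\Delta_{1/2}}(\bff)>0.
\end{equation*}
Then there is a law $\rho$ with marginals $1/2$, supported on $L_0\cup L_s\cup L_k$, such that $\rho(\ba)\geq c$ for all $\ba\in L_s$ and
\begin{equation}\label{eq:onelayer}
\Lambda_{(1-\gamma)\sigma+\gamma\rho}(\bff)\geq(\delta/2)^C.
\end{equation}
The constants $c$ and $C$ depend only on $k$.
\end{proposition}

\begin{proof}
Let $c_0$ be given by Theorem \ref{thm:seed}. Fix $\eta>0$ so small that, for every $m$, a Hamming ball of radius $\eta m$ in $\{0,1\}^m$ has at most $e^{c_0m/2}$ points. Choose an even integer $m\leq C\log(2/\delta)$ that is large enough for Theorem \ref{thm:seed} and satisfies
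\begin{equation}\label{eq:m}
\frac{\delta}{4(m+1)}\geq e^{-c_0m/2}.
\end{equation}
Let $M$ be the middle layer of $\{0,1\}^m$, so that $|M|\geq2^m/(m+1)$.

Define random maps $\iota^1,\ldots,\iota^k:\{0,1\}^m\to\{0,1\}^n$ by making the following choice independently for each $i\in[n]$. With probability $1-\gamma$, draw $\ba$ from $\sigma$ and set $\iota^j(u)_i=a_j$ for all $j$ and $u$. With probability $\gamma$, draw $l\in[m]$ uniformly and set $\iota^j(u)_i=u_l$ for all $j$ and $u$. If $U=(u^1,\ldots,u^k)$ is a fixed tuple and $\rho_U$ is the law of a uniformly chosen column of $U$, then
\begin{equation}\label{eq:sampling}
\E\prod_{j=1}^kf_j\left(\iota^j(u^j)\right)=\Lambda_{(1-\gamma)\sigma+\gamma\rho_U}(\bff).
\end{equation}

Consider the random set
\begin{equation*}
B:=\Bigg\{u\in M:\prod_{j=1}^kf_j\left(\iota^j(u)\right)\geq\delta/2\Bigg\}.
\end{equation*}
For $u\in M$ the product has mean $\delta$, by \eqref{eq:sampling}. Hence $\E|B|\geq\delta|M|/2$, and $|B|\geq\delta|M|/4$ with probability at least $\delta/4$. On this event, a greedy choice and \eqref{eq:m} give at least $e^{-c_0m}2^m$ points of $B$ at mutual distances greater than $\eta m$.

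Call $U\in M^k$ \emph{good} if all its columns lie in $L_0\cup L_s\cup L_k$ and $\rho_U(L_s)\geq\eta$. By Theorem \ref{thm:seed}, with probability at least $\delta/4$ some good tuple has all its rows in $B$. For such a tuple, each factor $f_j(\iota^j(u^j))$ is at least $\delta/2$. There are at most $2^{km}$ good tuples, so by \eqref{eq:sampling} one of them satisfies
\begin{equation*}
\Lambda_{(1-\gamma)\sigma+\gamma\rho_U}(\bff)\geq2^{-km}\,\frac{\delta}{4}\left(\frac{\delta}{2}\right)^k\geq(\delta/2)^C.
\end{equation*}

It remains to spread the mass of $\rho=\rho_U$ over all of $L_s$. All rows of $U$ lie in $M$, so $\rho$ has marginals $1/2$. The constant columns contribute equally to all marginals. Therefore, for each $j$,
\begin{equation*}
\rho\{\ba\in L_s:a_j=1\}=\frac{s}{k}\rho(L_s),\qquad\rho\{\ba\in L_s:a_j=0\}=\frac{k-s}{k}\rho(L_s).
\end{equation*}
It follows that the set $\cS$ of columns in $L_s$ of mass at least $\beta:=\eta/(k2^k)$ satisfies condition (i) of Lemma \ref{lem:closure}.

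If $\cS\neq L_s$, then condition (ii) fails for some $\ba,\bb,i,j$. Remove mass $\beta$ from each of $\ba$ and $\bb$, and distribute it equally among $\ba$, $\bb$, $\ba-i+j$, and $\bb-j+i$. By Lemma \ref{lem:exchange} with $I=\{i,j\}$ and Lemma \ref{lem:mix}, the marginals are unchanged, and the new value of the left-hand side of \eqref{eq:onelayer} is at least the square of the old one. Every column of the strictly larger set $\cS\cup\{\ba-i+j\}$ now has mass at least $\beta/2$. We repeat the step with this set and with $\beta/2$ in place of $\beta$. After at most $2^k$ steps we reach $\cS=L_s$.
\end{proof}

\begin{proposition}\label{prop:alllayers}
Let $p\in(0,1)$ and $\{0,k\}\subset W\subset\{0,\ldots,k\}$. If $\delta:=\Lambda_{\Delta_p}(\bff)>0$, then there is a law $\nu$ with marginals $p$ such that
\begin{equation*}
\nu(\ba)\geq c\ \text{ if }|\ba|\in W,\qquad\nu(\ba)=0\ \text{ if }|\ba|\notin W,\qquad\Lambda_\nu(\bff)\geq(\delta/2)^C.
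\end{equation*}
The constants $c$ and $C$ depend only on $k$ and $p$.
\end{proposition}

\begin{proof}
Put $\gamma=\min(p,1-p)/k$. Then $\Delta_p$ is the sum of $k$ copies of $\gamma\Delta_{1/2}$ and a nonnegative measure on $\{\zero,\one\}$. For each $s\in W\setminus\{0,k\}$ in turn, apply Proposition \ref{prop:onelayer} to one of the copies, with $(1-\gamma)\sigma$ equal to the rest of the current law. At least one copy is never used, so each constant column retains mass at least $\gamma/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta=|\cA|/2^n>0$. Apply Proposition \ref{prop:alllayers} with $p=1/2$ and with every $f_j$ equal to the indicator function of $\cA$. A matrix whose columns are drawn from $\nu$ is a $W$-diagram unless some column with weight in $W$ never appears. Since $\cA$ contains no $W$-diagram,
\begin{equation*}
(\delta/2)^C\leq\Lambda_\nu(\bff)\leq2^k(1-c)^n.
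\end{equation*}
Thus $\delta$ is exponentially small in $n$.
\end{proof}

We turn to the comparison of two laws. Fix $0\leq s<k$ and put $\cC=L_s\cup L_{s+1}$. An \emph{edge in direction $j$} is a pair of columns in $\cC$ that differ only in their $j$th entry. These edges form a connected graph on $\cC$ of maximum degree at most $k$, and every direction occurs. For $g:\{0,1\}^k\to[0,\infty)$, define
\begin{equation*}
D(g):=\sum_{\text{edges }\{\ba,\bb\}}\frac{(g(\ba)-g(\bb))^2}{g(\ba)+g(\bb)},
\end{equation*}
with the convention $0/0=0$.

\begin{lemma}\label{lem:local}
Let $\nu_0,\nu_1$ be laws with the same marginals, and suppose that $\xi:=\nu_1-\nu_0$ is nonnegative outside $\cC$. If $g(\ba)=\prod_jg_j(a_j)$ with $g_j:\{0,1\}\to[0,\infty)$, then
\begin{equation*}
\sum_{\ba}\xi(\ba)g(\ba)\geq-C_kD(g).
\end{equation*}
\end{lemma}

\begin{proof}
If $g$ vanishes on $\cC$, the left-hand side is nonnegative. Otherwise we may assume by homogeneity that $\max_{\cC}g=g(\ba^*)=1$, where $\ba^*\in\cC$. Put $\varepsilon=2^k\sqrt{2D(g)}$. The negative part of $\xi$ is supported on $\cC$ and has mass at most $1$, so the left-hand side is at least $-1$. This suffices when $\varepsilon\geq1/2$.

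Suppose that $\varepsilon<1/2$. Along each edge, $g$ changes by at most $\sqrt{2D(g)}$, so $1-\varepsilon\leq g\leq1$ on $\cC$ by connectivity. Using an edge in direction $j$, we see that $g_j(0)$ and $g_j(1)$ are positive, and that their ratio lies between $1-\varepsilon$ and $(1-\varepsilon)^{-1}$. Hence, on all of $\{0,1\}^k$,
\begin{equation*}
g(\ba)=\prod_{j=1}^k\left(1+\varepsilon_j|a_j-a_j^*|\right)\quad\text{with }|\varepsilon_j|\leq2\varepsilon.
\end{equation*}
Expand the product. The terms of degree $0$ and $1$ in the $\varepsilon_j$ are annihilated by $\xi$, because $\nu_0$ and $\nu_1$ have the same marginals. The other terms contribute $O_k(\varepsilon^2)=O_k(D(g))$.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $\nu_0,\nu_1$ be as in Lemma \ref{lem:local}, and suppose that both give mass at least $\kappa>0$ to every column in $\cC$. Then $\Lambda_{\nu_1}(\bff)\geq\Lambda_{\nu_0}(\bff)^C$ for all $\bff$, where $C=C(k,\kappa)$.
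\end{proposition}

\begin{proof}
Put $\nu_t=\nu_0+t\xi$ and $Z(t)=\Lambda_{\nu_t}(\bff)$ for $t\in[0,1]$. We may assume that $Z(0)>0$. Then $Z(t)>0$ throughout, since the support of $\nu_t$ contains that of $\nu_0$. We shall show that
\begin{equation}\label{eq:ode}
Z'(t)\geq-CZ(t)\log\frac{1}{Z(t)}.
\end{equation}
Gr\"{o}nwall's inequality for $\log(1/Z)$ then gives $Z(1)\geq Z(0)^{e^C}$.

Fix $t$. We sample $\nu_t$ in two stages. First choose a random set $w$, which is either an edge or a single column, and then choose a uniform element of $w$. We can arrange that every edge is chosen with probability exactly $\kappa/k$. Indeed, the edges then account for mass at most $\kappa/2$ at each column of $\cC$, and single columns supply the rest.

Let $w_1,\ldots,w_n$ be the sets used for the $n$ columns. Conditionally on them, the rows $X^1,\ldots,X^k$ are independent. The row $X^j$ is uniform on a subcube, whose set $J_j$ of free coordinates consists of those $i$ for which $w_i$ is an edge in direction $j$. Let $F_j$ be the mean of $f_j$ on this subcube and put $F=\prod_jF_j$, so that $Z(t)=\E F$.

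For $b\in\{0,1\}$, let $g_j^i(b)$ be the conditional mean of $f_j$ when the $i$th coordinate of $X^j$ is overwritten by $b$. Put $g^i(\ba)=\prod_jg^i_j(a_j)$, and note that $g^i$ does not depend on $w_i$. The product rule and Lemma \ref{lem:local} give
\begin{equation}\label{eq:derivative}
Z'(t)=\sum_{i=1}^n\E\sum_{\ba}\xi(\ba)g^i(\ba)\geq-C_k\sum_{i=1}^n\E D(g^i)=-\frac{C_kk}{\kappa}\,\E\sum_{i=1}^nd_i.
\end{equation}
Here $d_i$ is the summand of $D(g^i)$ indexed by $w_i$ if $w_i$ is an edge, and $d_i=0$ otherwise.

Now fix $w_1,\ldots,w_n$. If $w_i=\{\ba,\bb\}$ is an edge, then $g^i(\ba)+g^i(\bb)=2F$. In particular, all $d_i$ vanish when $F=0$. When $F>0$ and $i\in J_j$, we have
\begin{equation*}
d_i=2Fb_i^2,\qquad\text{where }b_i:=F_j^{-1}\,\E_xf_j(x)(-1)^{x_i}
\end{equation*}
and $x$ is uniform on the $j$th subcube. Jensen's inequality for the probability density $f_j/F_j\leq1/F_j$ yields
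\begin{equation*}
\exp\Bigg(\sum_{i\in J_j}b_i^2\Bigg)\leq\frac{1}{F_j}\E_x\exp\Bigg(\sum_{i\in J_j}b_i(-1)^{x_i}\Bigg)\leq\frac{1}{F_j}\exp\Bigg(\frac12\sum_{i\in J_j}b_i^2\Bigg).
\end{equation*}
This is the level-one inequality $\sum_{i\in J_j}b_i^2\leq2\log(1/F_j)$. Summing over $j$ gives $\sum_id_i\leq4F\log(1/F)$. The function $x\log(1/x)$ is concave, so \eqref{eq:derivative} implies \eqref{eq:ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
Let $\mu$ have marginals $p$; necessarily $0<p<1$. We must show that $\Lambda_\mu(\bff)\geq\Lambda_{\Delta_p}(\bff)^C$. Choose $0<\theta<\min(\mu(\zero),\mu(\one))$ and write
\begin{equation*}
\mu=\theta\Delta_p+(1-\theta)\mu'.
\end{equation*}
The law $\mu'$ has the same marginals and the same support as $\mu$. Let $c_1$ be the constant $c$ of Proposition \ref{prop:alllayers}. Choose an integer $N$ so large that $t:=1-\theta^{1/N}\leq c_1$, and set
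\begin{equation*}
\mu_i:=(1-t)^i\Delta_p+\left(1-(1-t)^i\right)\mu',\qquad0\leq i\leq N.
\end{equation*}
Then $\mu_0=\Delta_p$ and $\mu_N=\mu$.

Suppose that $\delta:=\Lambda_{\Delta_p}(\bff)>0$, and let $\nu$ be given by Proposition \ref{prop:alllayers} for $W=\{0,s,s+1,k\}$. Since $k\geq2$, the set $W$ contains a weight strictly between $0$ and $k$. That layer has a column starting with $0$ and a column starting with $1$, so
\begin{equation*}
\nu(\one)\leq p-c_1\leq\mu_1(\one),\qquad\nu(\zero)\leq1-p-c_1\leq\mu_1(\zero).
\end{equation*}
Thus $\mu_1\geq\nu$ outside $\cC$. On $\cC$, both laws are bounded below by a positive constant depending only on $\mu$. Proposition \ref{prop:compare} now gives
\begin{equation*}
\Lambda_{\mu_1}(\bff)\geq(\delta/2)^C.
\end{equation*}

The factor $1/2$ can be removed. If $\delta\leq1-1/(2k)$, then $1/2\geq\delta^{2k}$. If $\delta>1-1/(2k)$, we use that each $f_j(X^j)$ has mean at least $\delta$, which gives $\Lambda_{\mu_1}(\bff)\geq1-k(1-\delta)\geq\delta^{2k}$. Hence there is a constant $K=K(\mu)\geq1$ such that $\Lambda_{\mu_1}(\bff)\geq\Lambda_{\Delta_p}(\bff)^K$ for all $\bff$.

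Finally, $\mu_{i+1}$ is obtained from $\mu_i$ by replacing $\Delta_p$ with $\mu_1$. Lemma \ref{lem:mix} shows that $\Lambda_{\mu_{i+1}}(\bff)\geq\Lambda_{\mu_i}(\bff)^K$, and the theorem follows with exponent $K^N$.
\end{proof}

\appendix

\section{A determinant argument}\label{app:A}

Here we prove Theorem \ref{thm:seed}. A \emph{tensor of order $\ell$} is a function $T:\{0,1\}^\ell\to\CC$, which we identify with the multilinear form
\begin{equation*}
T(v_1,\ldots,v_\ell)=\sum_{\ba\in\{0,1\}^\ell}T(\ba)\prod_{j=1}^\ell v_j(a_j),\qquad v_j=(v_j(0),v_j(1))\in\CC^2.
\end{equation*}
Its power $T^{\otimes m}$ is a multilinear form on functions $\{0,1\}^m\to\CC$. The coefficient of $T^{\otimes m}$ at $(u^1,\ldots,u^\ell)$ is the product of the values of $T$ on the $m$ columns. We always take $\ell\geq3$.

Call a tensor $S$ \emph{reduced} if $S(\zero)=S(\one)=1$, if $S$ vanishes on the columns of weight $1$ and $\ell-1$, and if
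\begin{equation}\label{eq:reduced}
\sum_{2\leq|\ba|\leq\ell-2}|S(\ba)|\leq1.
\end{equation}
The off-diagonal entries of a reduced tensor do not increase its norm at all.

\begin{lemma}\label{lem:norm}
If $S$ is reduced, then $|S^{\otimes m}(v_1,\ldots,v_\ell)|\leq\prod_j\|v_j\|$ for all $m\geq1$ and all $v_j:\{0,1\}^m\to\CC$.
\end{lemma}

\begin{proof}
Taking absolute values, we may assume that $S$ and the $v_j$ are nonnegative. First let $m=1$, and let $v_j=(x_j,y_j)$ be unit vectors. Write $v(\ba)=\prod_jv_j(a_j)$. Then $v(\zero)+v(\one)\leq x_1x_2+y_1y_2\leq1$. If $2\leq|\ba|\leq\ell-2$, relabel the positions so that $\ba$ begins with $0,0,1,1$. By the Cauchy--Schwarz inequality,
\begin{equation*}
v(\zero)+v(\one)+v(\ba)\leq(x_1x_3)(x_2x_4)+(y_1y_3)(y_2y_4)+(x_1y_3)(x_2y_4)\leq1.
\end{equation*}
Together with \eqref{eq:reduced}, this proves the case $m=1$.

For $m>1$, let $v_j^0$ and $v_j^1$ be the restrictions of $v_j$ obtained by fixing the last coordinate. By induction and then by the case $m=1$,
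\begin{equation*}
S^{\otimes m}(v_1,\ldots,v_\ell)\leq\sum_{\ba}S(\ba)\prod_j\big\|v_j^{a_j}\big\|\leq\prod_j\|v_j\|.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $T$ be a tensor with $T(\zero)=T(\one)=1$. Suppose that
\begin{equation*}
T(v_1,\ldots,v_\ell)=S(h_1v_1,\ldots,h_\ell v_\ell),
\end{equation*}
where $S$ is reduced and $h_1,\ldots,h_\ell\in\mathrm{GL}_2(\CC)$ satisfy $\prod_j|\det h_j|<1$. Then, for some $c>0$ and all large $m$, every $B\subset\{0,1\}^m$ with $|B|\geq e^{-cm}2^m$ contains elements $u^1,\ldots,u^\ell$, not all equal, whose columns all lie in the support of $T$.
\end{proposition}

\begin{proof}
Choose numbers $\tau_j>|\det h_j|^{1/2}$ with $\tau:=\prod_j\tau_j<1$. If $h_j$ has singular values $\sigma,\sigma'$, then $h_j^{\otimes m}$ has singular values $\sigma^i(\sigma')^{m-i}$ with multiplicities $\binom{m}{i}$. Since $\sqrt{\sigma\sigma'}<\tau_j$, the binomial tail bound shows that at most $e^{-2cm}2^m$ of them exceed $\tau_j^m$, for some $c>0$. Consequently, the space $\CC^B$ of functions supported on $B$ has a subspace $V_j$ of codimension at most $e^{-2cm}2^m$ on which
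\begin{equation*}
\big\|h_j^{\otimes m}v\big\|\leq\tau_j^m\|v\|.
\end{equation*}

Let $P_j$ be the orthogonal projection of $\CC^B$ onto $V_j$, and let $e_u$ be the indicator function of $u$. The sum $\sum_{u\in B}\|e_u-P_je_u\|^2$ equals the codimension of $V_j$ in $\CC^B$. Hence there is some $u\in B$ for which the vectors $v_j:=P_je_u$ satisfy
\begin{equation}\label{eq:close}
\sum_{j=1}^\ell\|e_u-v_j\|^2\leq\ell e^{-cm}.
\end{equation}
We have $\|v_j\|\leq1$, so Lemma \ref{lem:norm} gives $|T^{\otimes m}(v_1,\ldots,v_\ell)|\leq\tau^m$.

If the conclusion fails for $B$, then $T^{\otimes m}$ is diagonal on $\CC^B$, and
\begin{equation*}
T^{\otimes m}(v_1,\ldots,v_\ell)=\sum_{x\in B}\prod_{j=1}^\ell v_j(x).
\end{equation*}
The diagonal form has norm $1$ and takes the value $1$ at $(e_u,\ldots,e_u)$. Replacing its arguments one at a time and using \eqref{eq:close}, we see that the right-hand side is within $\ell e^{-cm/2}$ of $1$. This is a contradiction for large $m$.
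\end{proof}

We next reduce the hypothesis of Proposition \ref{prop:criterion} to the nonconstancy of one holomorphic function. Let $T_z$ be a family of tensors depending holomorphically on a parameter $z$ near $0$ in some $\CC^d$. Assume that $T_z(\zero)=T_z(\one)=1$ for all $z$, and that $T_0$ vanishes on all other columns. For small $\alpha,\beta\in\CC^\ell$, define
\begin{gather*}
P(\alpha):=T_z\big((1,\alpha_1),\ldots,(1,\alpha_\ell)\big),\qquad Q(\beta):=T_z\big((\beta_1,1),\ldots,(\beta_\ell,1)\big),\\
\Phi(\alpha,\beta,z):=\log P(\alpha)+\log Q(\beta)-\sum_{j=1}^\ell\log(1-\alpha_j\beta_j).
\end{gather*}
The critical points of $\Phi(\cdot,\cdot,z)$ are the solutions of
\begin{equation}\label{eq:critical}
\frac{\partial_jP}{P}+\frac{\beta_j}{1-\alpha_j\beta_j}=0,\qquad\frac{\partial_jQ}{Q}+\frac{\alpha_j}{1-\alpha_j\beta_j}=0,\qquad1\leq j\leq\ell.
\end{equation}
At $z=0$ we have $P=1+\prod_j\alpha_j$ and $Q=1+\prod_j\beta_j$. As $\ell\geq3$, the function $\Phi(\cdot,\cdot,0)$ equals $\sum_j\alpha_j\beta_j$ up to terms of order three, so the origin is a nondegenerate critical point. By the holomorphic implicit function theorem, for $z$ in a small polydisc the system \eqref{eq:critical} has a unique solution $(\alpha(z),\beta(z))$ near the origin. The critical value
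\begin{equation*}
\varphi(z):=\Phi(\alpha(z),\beta(z),z)
\end{equation*}
is holomorphic, and $\varphi(0)=0$.

\begin{lemma}\label{lem:phi}
If $\varphi$ is nonconstant, then $T_z$ satisfies the hypothesis of Proposition \ref{prop:criterion} for some $z$.
\end{lemma}

\begin{proof}
By the open mapping theorem, there are arbitrarily small $z$ with $\operatorname{Re}\varphi(z)<0$. Take such a $z$, and evaluate $P$ and $Q$ at $\alpha=\alpha(z)$ and $\beta=\beta(z)$. Set
\begin{equation*}
g_1=\begin{pmatrix}1/P&\beta_1/Q\\ \alpha_1/P&1/Q\end{pmatrix},\qquad g_j=\begin{pmatrix}1&\beta_j\\ \alpha_j&1\end{pmatrix}\quad(2\leq j\leq\ell),
\end{equation*}
and define $S(v_1,\ldots,v_\ell):=T_z(g_1v_1,\ldots,g_\ell v_\ell)$. Then $S(\zero)=S(\one)=1$.

Fix $j$ and write $P=P_0+\alpha_jP_1$, where $P_0$ and $P_1$ do not involve $\alpha_j$. The value of $S$ on the column with a single one, in position $j$, is a multiple of $\beta_jP_0+P_1$. This vanishes by \eqref{eq:critical}, because
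\begin{equation*}
\frac{\partial_jP}{P}+\frac{\beta_j}{1-\alpha_j\beta_j}=\frac{\beta_jP_0+P_1}{P\,(1-\alpha_j\beta_j)}.
\end{equation*}
In the same way, the equations involving $Q$ show that $S$ vanishes on the columns of weight $\ell-1$. Since $S\to T_0$ as $z\to0$, condition \eqref{eq:reduced} holds if $z$ is small enough. Thus $S$ is reduced. The matrices $h_j:=g_j^{-1}$ satisfy
\begin{equation*}
\prod_{j=1}^\ell|\det h_j|=\frac{|PQ|}{\prod_j|1-\alpha_j\beta_j|}=e^{\operatorname{Re}\varphi(z)}<1.\qedhere
\end{equation*}
\end{proof}

Lemma \ref{lem:phi} cannot be applied directly to tensors supported on $L_0\cup L_s\cup L_k$ when $2\leq s\leq k-2$. For such tensors $P$ and $Q$ have no linear terms, so the critical point stays at the origin and $\varphi\equiv0$. We get around this by requiring some of the $k$ rows to coincide.

Let $r\geq3$, $q\geq0$, and $y=(y_1,\ldots,y_q)\in\{0,1\}^q$, with $y_1=1$ if $q\geq1$. Put $\ell=r+q$. Let $R(r,y)\subset\{0,1\}^\ell$ consist of the columns
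\begin{align*}
\boldsymbol{p}_j&:=(\underbrace{0,\ldots,0}_{j-1},1,\underbrace{0,\ldots,0}_{r-j},y_1,\ldots,y_q),&&1\leq j\leq r,\\
\boldsymbol{t}_i&:=(\underbrace{y_i,\ldots,y_i}_{r+i-1},1-y_i,y_{i+1},\ldots,y_q),&&1\leq i\leq q.
\end{align*}
These $\ell$ columns are distinct and nonconstant.

\begin{lemma}\label{lem:euclid}
Let $0<s<k$ and $k\neq2s$. After replacing $s$ by $k-s$ if necessary, there are $r,y$ as above and positive integers $n_1,\ldots,n_\ell$ such that
\begin{equation*}
\sum_{j=1}^\ell n_j=k,\qquad\sum_{j=1}^\ell n_ja_j=s\quad\text{for all }\ba\in R(r,y).
\end{equation*}
\end{lemma}

\begin{proof}
Let $d=\gcd(s,k-s)$. Running the subtractive Euclidean algorithm backwards, we reach $(s,k-s)$ from $(d,d)$ by a nonempty sequence of steps of the two types
\begin{equation*}
\text{type }0:\ (d_1,d_0)\mapsto(d_1,d_0+d_1),\qquad\text{type }1:\ (d_1,d_0)\mapsto(d_1+d_0,d_0).
\end{equation*}
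Replacing $s$ by $k-s$ interchanges the types, so we may assume that the first step has type $0$. The maximal initial run of type $0$ steps leads to $(d,(r-1)d)$ for some $r\geq3$. Let $y_1,\ldots,y_q$ be the types of the remaining steps. Set $n_1=\cdots=n_r=d$. If the step of type $y_i$ is applied to $(d_1,d_0)$, set $n_{r+i}=d_1$ when $y_i=0$, and $n_{r+i}=d_0$ when $y_i=1$.

Count position $j$ with multiplicity $n_j$. We claim that if $(d_1,d_0)$ is the pair reached after $i$ of the remaining steps, then each of $\boldsymbol{p}_1,\ldots,\boldsymbol{p}_r,\boldsymbol{t}_1,\ldots,\boldsymbol{t}_i$ has $d_1$ ones and $d_0$ zeros in its first $r+i$ positions. This is clear for $i=0$. A step of type $0$ appends $d_1$ zeros to each earlier column, and its new column consists of $d_0+d_1$ zeros followed by $d_1$ ones. A step of type $1$ is symmetric. The claim follows by induction, and the case $i=q$ is the lemma.
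\end{proof}

For example, $k=5$ and $s=3$ give the multiplicities $(1,1,1,2)$ and the four columns $1001$, $0101$, $0011$, and $1110$.

\begin{proposition}\label{prop:nonconstant}
For $z=(\varepsilon,z_1,\ldots,z_q)$, let $T_z$ take the value $1$ on $\zero$ and $\one$, the value $\varepsilon$ on each $\boldsymbol{p}_j$, the value $z_i$ on $\boldsymbol{t}_i$, and the value $0$ elsewhere. Then the associated function $\varphi$ is nonconstant.
\end{proposition}

\begin{proof}
Throughout, $j$ and $j'$ range over $[r]$, while $i$ and $l$ range over $[q]$. Write $\alpha_i'=\alpha_{r+i}$ and $\beta_i'=\beta_{r+i}$. Grouping the columns according to their first $r$ entries, we obtain
\begin{align*}
P&=H_0(\alpha')+G_0(\alpha')\prod_j\alpha_j+\varepsilon K_0(\alpha')\sum_j\alpha_j,\\
Q&=H_1(\beta')+G_1(\beta')\prod_j\beta_j+\varepsilon K_1(\beta')\sum_j\prod_{j'\neq j}\beta_{j'}.
\end{align*}
Here $G_0$ is a polynomial that does not involve $\varepsilon$, and
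\begin{gather*}
H_0=1+\sum_{i:\,y_i=0}z_i\alpha_i'\prod_{l>i:\,y_l=1}\alpha_l',\qquad K_0=\prod_{l:\,y_l=1}\alpha_l',\\
H_1=1+\sum_{i:\,y_i=1}z_i\beta_i'\prod_{l>i:\,y_l=0}\beta_l',\qquad K_1=\prod_{l:\,y_l=0}\beta_l',\\
G_1=\prod_l\beta_l'+\sum_{i:\,y_i=0}z_i\prod_{l<i}\beta_l'\prod_{l>i:\,y_l=0}\beta_l'.
\end{gather*}
Fix small nonzero $z_1,\ldots,z_q$, and regard $\varepsilon$ as the only variable.

We first solve \eqref{eq:critical} at $\varepsilon=0$. Set $\alpha_j=\beta_j=0$ for all $j\in[r]$, and define successively, for $i=q,q-1,\ldots,1$,
\begin{align*}
\alpha_i'&=0,&\beta_i'&=-z_i\prod_{l>i:\,y_l=1}\alpha_l'&&\text{if }y_i=0,\\
\beta_i'&=0,&\alpha_i'&=-z_i\prod_{l>i:\,y_l=0}\beta_l'&&\text{if }y_i=1.
\end{align*}
At this point $P=Q=1$, and all the denominators in \eqref{eq:critical} equal $1$. The equations for the first $r$ positions hold because all their terms vanish. The others read $\partial H_0/\partial\alpha_i'=-\beta_i'$ and $\partial H_1/\partial\beta_i'=-\alpha_i'$. When $y_i=0$, the first of these is the definition of $\beta_i'$. When $y_i=1$, both of its sides vanish, since every monomial of $\partial H_0/\partial\alpha_i'$ has a factor $\alpha_l'$ with $y_l=0$. The second equation is symmetric. The point lies near the origin, so by uniqueness it is $(\alpha(z),\beta(z))$ for $\varepsilon=0$.

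Let $\kappa_0,\kappa_1,\lambda$ be the values of $K_0,K_1,G_1$ at this point. By downward induction, $\alpha_i'\neq0$ when $y_i=1$, and $\beta_i'\neq0$ when $y_i=0$. Hence $\kappa_0\kappa_1\neq0$. If $q=0$, then $\kappa_0=\kappa_1=\lambda=1$. If $q\geq1$, then $y_1=1$, so every term of $G_1$ has the factor $\beta_1'=0$, and $\lambda=0$. In both cases,
\begin{equation}\label{eq:nonzero}
\kappa_0\neq0,\qquad r\kappa_1-\kappa_0\lambda\neq0.
\end{equation}

Now let $\varepsilon\to0$. The critical point moves by $O(\varepsilon)$. In particular, $\alpha_j,\beta_j=O(\varepsilon)$ for $j\in[r]$, and $P,Q=1+O(\varepsilon)$. Since $r\geq3$, the first equation in \eqref{eq:critical} gives
\begin{equation*}
\beta_j=-\kappa_0\varepsilon+O(\varepsilon^2).
\end{equation*}
Substituting this into the second equation gives
\begin{equation*}
\alpha_j=-\left(\lambda(-\kappa_0)^{r-1}+(r-1)\kappa_1(-\kappa_0)^{r-2}\right)\varepsilon^{r-1}+O(\varepsilon^r).
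\end{equation*}
Because $\varphi$ is a critical value, its derivative in $\varepsilon$ is the partial derivative of $\Phi$ at the critical point. Therefore
\begin{align*}
\frac{\partial\varphi}{\partial\varepsilon}&=\frac{K_0}{P}\sum_j\alpha_j+\frac{K_1}{Q}\sum_j\prod_{j'\neq j}\beta_{j'}\\
&=r(-\kappa_0)^{r-1}(r\kappa_1-\kappa_0\lambda)\,\varepsilon^{r-1}+O(\varepsilon^r).
\end{align*}
By \eqref{eq:nonzero}, this does not vanish identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
If $k=2s$, take two distinct elements of $B$ and repeat each of them $s$ times. Suppose that $k\neq2s$. Complementing all elements of $B$ shows that the assertions for $s$ and $k-s$ are equivalent, so we may take $r$, $y$, and $n_1,\ldots,n_\ell$ as in Lemma \ref{lem:euclid}.

By Proposition \ref{prop:nonconstant} and Lemma \ref{lem:phi}, Proposition \ref{prop:criterion} applies to a tensor supported on $R(r,y)\cup\{\zero,\one\}$. Thus, if $c_0$ is small and $m$ is large, $B$ contains $\ell$ elements, not all equal, whose columns lie in this set. Repeat the $j$th of them $n_j$ times. Every column of the resulting $k$-tuple has weight $0$, $s$, or $k$.
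\end{proof}

\section{Further directions}\label{app:B}

We mention two extensions that our arguments do not reach.

The first concerns the two consecutive layers in Theorem \ref{thm:hitting}. For a support such as $L_0\cup L_2\cup L_5\subset\{0,1\}^5$, Proposition \ref{prop:alllayers} still gives a polynomial lower bound, but only for a law that depends on the functions. Proposition \ref{prop:compare} removes this dependence by changing one row at a time, which is impossible when each entry of a column is determined by the others. We do not know whether Corollary \ref{cor:hitting} remains true without the hypothesis on the correlation.

The second concerns diagrams without symmetry. Let $R\subset\{0,1\}^k$ be a set of nonconstant columns, and consider families with no nonconstant $k$-tuple whose columns all lie in $R\cup\{\zero,\one\}$. For an exponential saving, it is necessary that some law supported on $R$ have equal marginals, since otherwise the middle layer of $\{0,1\}^n$ is such a family. Is this condition also sufficient? A small test case asks for the six sets
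\begin{equation*}
K\cup P_i\cup P_j,\qquad1\leq i<j\leq4,
\end{equation*}
where $K,P_1,\ldots,P_4$ are disjoint and the $P_i$ are nonempty. Every nonconstant column of this configuration has weight $3$, so the function $\varphi$ of Appendix \ref{app:A} vanishes identically. Nor can we identify rows, as we did in Lemma \ref{lem:euclid}. Within a single layer of $\{0,1\}^n$ the four sets $P_i$ have the same size, so if two of the six sets coincide then all of them do.

\end{document}
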